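\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Ag}{\mathfrak{A}_g}
\newcommand{\Sg}{\mathcal{S}_g}
\newcommand{\Fl}{\mathfrak{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
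\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Asymptotic transversality of the supersingular locus]{On the Asymptotic Transversality of the Supersingular Locus and a Fixed Family of Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Every Hodge generic subvariety of $\Ag$ over a number field, of dimension at least the codimension of the supersingular locus, is shown to have supersingular points modulo all large primes. In complementary dimension we prove an asymptotic mass formula and show that almost all of the intersection is transversal. In particular, supersingular hyperelliptic curves of genus $5$ exist in every sufficiently large characteristic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix $g\geqslant2$ and $N\geqslant3$. We write $\Ag$ for the moduli scheme of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure, and $\Sg$ for its supersingular locus over $k=\overline{\mathbb F}_p$. By Li and Oort \cite{LO}, $\Sg$ is projective, of pure dimension and codimension
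$$n=\lfloor g^2/4\rfloor,\qquad c=\lfloor (g+1)^2/4\rfloor .$$
Families of curves have been intersected with $\Sg$ one genus at a time. Supersingular hyperelliptic curves exist in every odd characteristic for $g=3$ by Oort \cite{Oort}, and for $g=4$ by \cite{Hyp4}. Without the hyperelliptic condition, existence is known for $g=4$ \cite{KHS}, and for $g=5,6$ by work of Ray (see \cite{Gen5}). For hyperelliptic curves of genus $5$ there are computations for small $p$ \cite{OK}. Pieper \cite{Pieper} described the tangent spaces of the branches of $\mathcal S_3$ and found that they can touch the hyperelliptic locus. In the unlikely range, Urbanik and Yang \cite{UY} proved that for $g\geqslant16$ the positive-dimensional families of supersingular Jacobians, taken over all $p$, are not Zariski dense in the Torelli locus.

One would like to know whether the dimension count is right in general. Does a family of dimension at least $c$, defined over a number field, have supersingular members for all large $p$? If the dimension equals $c$, is there an analogue of the Deuring--Igusa count for the Legendre family? Intersection numbers alone do not answer this. The family is not closed in $\Ag$, and its boundary may meet $\Sg$ in excess dimension and with multiplicities that grow with $p$. In dimension $c$ one also cannot deform out of the boundary, since the points sought are isolated. This article answers both questions.

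Let $\omega$ be the Hodge bundle, with Chern forms $\lambda_i$. A full flag $\Phi_1\subset\dots\subset\Phi_g=\omega_x$ defines a $c$-dimensional subspace
$$\cN_\Phi=\sum_{i+j\leqslant g+1}\Phi_i\cdot\Phi_j\ \subset\ \Sym^2\omega_x=\Omega_{\Ag,x}.$$
A subvariety $X\subset\Ag$ is \emph{non-degenerate} if $\cN_\Phi\to\Omega_{X,x}$ is injective for some smooth point $x\in X(\CC)$ and some $\Phi$. Let $\Theta=\widetilde Q_{(g,g-2,g-4,\dots)}(\omega)$ be Pragacz's polynomial in the $\lambda_i$ (Section \ref{SecForms}). For $g=2,3,4,5$ it equals $\lambda_2$, $\lambda_3\lambda_1$, $\lambda_4\lambda_2$ and $\lambda_5(\lambda_3\lambda_1-2\lambda_4)$. For $\dim X=c$ put
$$\vol(X)=\int_{X(\CC)}\Theta,\qquad f_g(p)=\frac{\lambda_1^n\cdot[\Sg]}{\int_{\Ag(\CC)}\lambda_1^n\,\Theta}.$$
For instance $f_2(p)=(p-1)(p^2-1)$ and $f_3(p)=(p-1)^2(p^3-1)(p^4-1)$, see \cite{GH}.

Choose a place of $\overline\QQ$ above each $p$, and let $X_p$ be the reduction of $X$. Since $\Sg$ is singular, we follow \cite{Pieper} and work with its \emph{branches}, the irreducible components $\cW$ of its formal completion at a point $x$. For $x\in X_p\cap\Sg$, the pair $(x,\cW)$ is \emph{isolated} if $\cW\cap X_p=\{x\}$. It is \emph{transversal} if $\cW$ and $X_p$ are smooth at $x$ with complementary tangent spaces.

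\begin{mainthm}\label{ThmA}
Let $X\subset\Ag$ be an irreducible closed subvariety over $\overline\QQ$ which is non-degenerate of dimension $c$. Then $\vol(X)>0$, and as $p\to\infty$:
\begin{enumerate}
\item[i)] The number of transversal pairs is $(\vol(X)+o(1))f_g(p)$.
\item[ii)] The intersection multiplicities of the isolated non-transversal pairs add up to $o(f_g(p))$.
\item[iii)] If $Y_p\subsetneq X_p$ are closed subsets of bounded degree, then only $o(f_g(p))$ isolated pairs have $x\in Y_p$.
\end{enumerate}
\end{mainthm}

Recall that $X$ is \emph{Hodge generic} if it lies in no proper special subvariety. This holds whenever its monodromy is Zariski dense in $\Sp_{2g}$.

\begin{mainthm}\label{ThmB}
Let $X\subset\Ag$ be an irreducible, locally closed, Hodge generic subvariety over $\overline\QQ$ with $\dim X\geqslant c$. Then $X$ is non-degenerate, and $X_p$ has supersingular points for all large $p$. For each $b$ and all $p$ large in terms of $b$, no proper closed subset of $X_p$ of degree at most $b$ contains all of them.
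\end{mainthm}

The hyperelliptic locus $\mathfrak H_g$ has dimension $2g-1$. So $g=5$ is the last genus in which it is expected to meet $\Sg$, and there the expected dimension is zero.

\begin{mainthm}\label{ThmC}
For all large $p$ there is a smooth supersingular hyperelliptic curve of genus $5$ over $\overline{\mathbb F}_p$ with automorphism group $\ZZ/2$. If each such curve is counted once for every branch of $\mathcal S_5$ which is transversal to $\mathfrak H_5$ at its moduli point, their number is asymptotic to
$$\frac{77}{2\cdot12!}\,f_5(p).$$
\end{mainthm}

Smooth plane quintics and Prym varieties of dimension $10$ are further cases of expected dimension zero. Our lower bounds on $p$ are not effective. Also, branches cannot be replaced by points in Theorem \ref{ThmA}: every supersingular point of $\mathfrak A_1\times\mathfrak A_1\subset\mathfrak A_2$ lies on $p+1$ branches. We do not know whether they can be when $X$ is Hodge generic.

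The proof has two main steps. First, $\Sg$ lifts birationally to the flag bundle of $\omega$, where tangency to $X$ is a condition of codimension $n+1$. The lift fails to be an immersion along an ideal whose degree we control, and a Nullstellensatz which is uniform in $p$ controls the multiplicities. Second, a Hecke invariant cycle has asymptotically no unlikely intersection with a fixed subvariety, even when multiplicities and excess components are counted (Theorem \ref{ThmNegl}). The reason is that all Hecke translates of the subvariety would have equally large intersections, while many translates fit into a variety of small degree.

Theorem \ref{ThmA} is a counterpart in characteristic $p$ of the equidistribution of Hodge loci due to Tayou and Tholozan \cite{TT}. The interpolation in the second step is the polynomial method in the form of Chardin--Philippon and Walsh \cite{CP,Walsh}. Obtaining generic transversality over $\CC$ from Ax--Schanuel is an idea taken from \cite{ES,KU}.

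Section 2 fixes conventions and collects estimates for Segre classes. Sections 3 and 4 carry out the two steps. Section 5 proves Theorems \ref{ThmA} and \ref{ThmB}, and Section 6 contains Theorem \ref{ThmC} and other examples.

\section{Preliminaries}
\subsection{Large primes}
Put $\lambda=\det\omega$ and $D=D_p=\lambda^n\cdot[\Sg]$. We fix a non-principal ultrafilter on the set of primes. Limits, the symbols $O$ and $o$, and ``almost all $p$'' refer to it. As it is arbitrary, the theorems follow in their usual sense.

The ultraproduct of the fields $\overline{\mathbb F}_p$ contains $\overline\QQ$ through the chosen places, and we identify it with $\CC$. Varieties, morphisms and coherent ideals over this field are called \emph{fixed}. They have reductions for almost all $p$, which we denote by the same letters. A sequence of subvarieties of bounded degree is the reduction of a fixed subvariety. Implied constants may depend on fixed objects, unless we say otherwise.

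\subsection{The flag bundle}\label{SecFlag}
Let $\Fl\to\Ag$ be the bundle of full flags $\Phi$ in $\omega$, so that $\Fl(\CC)=\Gamma\backslash\Sp_{2g}(\mathbb R)/U(1)^g$ with $\Gamma=\Gamma(N)$. The spaces $\cN_\Phi$ form a vector bundle $\cN$ on $\Fl$. Each $\gamma\in\Sp_{2g}(\QQ)$ defines a Hecke correspondence $\pi_1,\pi_2:\Fl_\gamma\to\Fl$. For almost all $p$ it is finite \'etale and comes from a prime-to-$p$ quasi-isogeny. A \emph{translate} of an irreducible closed $W\subset\Fl$ is $\pi_2(W')$, where $W'$ is a component of $\pi_1^{-1}(W)$ for some $\gamma$. Since $\Sp_{2g}(\QQ)$ is dense in $\Sp_{2g}(\mathbb R)$, a fixed $W\neq\Fl$ has infinitely many translates.

Over $\CC$ the bundle $\omega$ extends to a nef bundle on a smooth projective toroidal compactification, and $\lambda$ is ample on the minimal compactification. So for large $a$ the line bundle
$$L_\Fl=\lambda^a\otimes\bigotimes_j\det(\omega/\Phi_j)$$
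is nef on the compactified flag bundle, and its sections there embed $\Fl$ in a projective space. Let $\overline\Fl$ be the closure of the image. Let $\delta(W)$ be the degree of $L_\Fl$ on the toroidal closure of $W$. By nefness $\deg W\leqslant\delta(W)$. Hecke correspondences extend after refining the fans, and $\pi_1^*L_\Fl\cong\pi_2^*L_\Fl$. The projection formula therefore gives, for $W_\gamma=\pi_2(W')$,
\begin{equation}\label{EqDelta}
\deg(W'/W)\,\delta(W)=\deg(W'/W_\gamma)\,\delta(W_\gamma).
\end{equation}

\subsection{Segre classes}
Let $Z$ be a projective variety of dimension $m$, and let $J$ be an ideal on $Z$ or on a scheme to which $Z$ maps. We write $s(J;Z)=\sum s_j(J;Z)$ for the Segre class of the zero scheme $\cV(J)$ in $Z$, graded by dimension \cite[Chapter 4]{Fulton}. A line bundle $L$ \emph{generates} $J$ if $L$ and $J\mathcal O_Z\otimes L$ are globally generated. If $E$ is the exceptional divisor of the blow-up of $J$, we then put
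$$\Lambda_L(J;Z)=L^m-(L-E)^m=\sum_j\binom mj L^j\cdot s_j(J;Z).$$
If $J\mathcal O_Z=0$ this means $\Lambda_L(J;Z)=L^m$. These definitions extend linearly to effective cycles. The class $L-E$ is nef, and
\begin{equation}\label{EqLambda}
\Lambda_L(J;Z)=\sum_{i=0}^{m-1}E\cdot L^i\cdot(L-E)^{m-1-i}.
\end{equation}
If $H$ is the generic member of a base point free linear system, defined over an extension of the ground field, then $s_{j-1}(J;Z\cap H)=H\cdot s_j(J;Z)$.

\begin{lem}\label{LemSegre}
Suppose that $L$ generates $J,J_1,\dots,J_t$.
\begin{enumerate}
\item[i)] Let $\alpha$ be a monomial of degree $j$ in Chern classes of globally generated bundles $\mathcal E$ with $aL-c_1(\mathcal E)$ nef. Then the absolute values of the contributions of the connected components of $\cV(J)$ to $\alpha\cdot s_j(J;Z)$ add up to at most $C(a,m)\Lambda_L(J;Z)$.
\item[ii)] If $\ord J\leqslant\max_i\ord J_i$ for all valuations, then $\Lambda_L(J;Z)\leqslant\sum_i\Lambda_L(J_i;Z)$. In particular $\Lambda_L$ decreases when the ideal grows, and
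$$\Lambda_{2L}(J_1J_2;Z)\leqslant2^m\bigl(\Lambda_L(J_1;Z)+\Lambda_L(J_2;Z)\bigr).$$
\item[iii)] If $m\geqslant1$, then $\Lambda_{tL}(J_1\cdots J_t;Z)\geqslant\sum_i\Lambda_L(J_i;Z)$.
\end{enumerate}
\end{lem}
\begin{proof}
The cases in which an ideal vanishes on $Z$ are immediate. Otherwise pass to a normal model on which all the ideals are invertible.

For i), write $\pm\alpha\cdot s_j=\alpha\cdot E\cdot(L-(L-E))^{m-j-1}$ and expand. The operators $c_i(\mathcal E)$ and $c_1(\mathcal E)^i-c_i(\mathcal E)$ preserve effectivity \cite[Example 12.1.7]{Fulton}. So on each part of $E$ every term is bounded by a multiple of a term of \eqref{EqLambda}.

For ii), the subspace $H^0(u(L-E))\subset H^0(uL)$ has codimension $\Lambda_L(J;Z)u^m/m!+o(u^m)$ as $u\to\infty$, and it contains $\bigcap_iH^0(u(L-E_i))$. For the product use $\ord J_1J_2\leqslant\max(\ord J_1^2,\ord J_2^2)$.

Part iii) follows from \eqref{EqLambda}, because $(tL-\sum_jE_j)-(L-E_i)$ is nef.
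\end{proof}

Now suppose that $Z$ maps to $\PP^r$, with hyperplane class $h$. Let $V\subset\PP^r$ be a variety of dimension $v$, and let $y$ be a linear projection to $\PP^v$ whose centre misses $V$. Denote by $\Delta$ the ideal of the diagonal of $\PP^r\times\PP^r$. Denote by $\Delta_y$ the ideal on $\PP^v\times\PP^r$ generated by the forms $u_iy_j(z)-u_jy_i(z)$.

\begin{lem}\label{LemProduct}
Let $\fb\supset I_V\mathcal O_Z$ be an ideal on $Z$. Then
\begin{equation}\label{EqGraph}
s(\Delta_y+\fb;\PP^v\times Z)=(1+h)^{-v-1}\cap s(\fb;Z).
\end{equation}
If $L$ generates $\fb$ and $L-h$ is globally generated, then
$$\Lambda_{h\boxtimes L}(\Delta+\fb;V\times Z)\leqslant C(v,m)\deg V\cdot\Lambda_L(\fb;Z).$$
\end{lem}
\begin{proof}
The smooth projection $\PP^v\times Z\to Z$ maps $\cV(\Delta_y+\fb)$ isomorphically onto $\cV(\fb)$. So the first normal cone is an extension of the second by $y^*T\PP^v$, which gives \eqref{EqGraph} \cite[Examples 4.1.6 and 4.2.6]{Fulton}. The ideal $\Delta+\fb$ contains the pullback of $\Delta_y+\fb$ under the finite map $V\times Z\to\PP^v\times Z$. Now apply Lemma \ref{LemSegre} ii) and i).
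\end{proof}

\subsection{Invariant forms}\label{SecForms}
Let $LG$ be the Grassmannian of Lagrangian subspaces $R$ of a symplectic space of dimension $2g$, and let $U_1\subset\dots\subset U_g$ be an isotropic flag. For a strict partition $\sigma$ with parts at most $g$, the Schubert variety
\begin{equation}\label{EqSchubert}
\{R:\ \dim(R\cap U_{g+1-\sigma_i})\geqslant i\text{ for all }i\}
\end{equation}
has class $\widetilde Q_\sigma(R^\vee)$, a polynomial in the Chern classes of $R^\vee$. These classes form a basis of $H^*(LG)$. The dual basis is obtained by taking complements of partitions in $\{1,\dots,g\}$ \cite[Section 6]{Pragacz}. Thus $(g,g-2,\dots)$ is dual to $\sigma^0=(g-1,g-3,\dots)$.

The ring of invariant forms on the Siegel space is isomorphic to $H^*(LG)$, with $\lambda_i$ corresponding to $c_i(R^\vee)$. By Kostant's description of the harmonic representatives of Schubert classes \cite{Kostant}, $\Theta$ is at each point a positive multiple of the average over all flags $\Phi$ of $i^{c^2}\xi_\Phi\wedge\bar\xi_\Phi$. Here $\xi_\Phi$ is a unit vector in $\det\cN_\Phi$. Consequently, \emph{a variety $X$ of dimension $c$ is non-degenerate if and only if $\vol(X)>0$}. Also, $f_g(p)$ is a positive constant times $D$.

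\section{Deformation theory}
\subsection{Dieudonn\'e modules}
Let $A$ be a principally polarized supersingular abelian variety over $k$ with $a$-number one. Let $M$ be its contravariant Dieudonn\'e module, and put $M_i=(F,V)^iM$. We identify de Rham cohomology with $M/pM$ and $\omega$ with $VM/pM$, suppressing a Frobenius twist.

\begin{lem}\label{LemDieu}
\begin{enumerate}
\item[i)] $M_0\supset\dots\supset M_g$ is the unique chain of Dieudonn\'e modules starting at $M$ whose $i$-th quotient $M_i/M_{i+1}$ has length $i+1$ and is killed by $F$ and $V$.
\item[ii)] The maps $F,V:M_i/M_{i+1}\to M_{i+1}/M_{i+2}$ are injective. In particular $M_{i+1}\cap VM=VM_i$.
\item[iii)] For $i<g$, the image of $VM_i$ in $\omega$ is the kernel of $V^{g-i}$ and has dimension $g-i$.
\item[iv)] $\langle M_i,M_j\rangle\equiv0\bmod p$ if $i+j\geqslant g+1$.
\end{enumerate}
\end{lem}
\begin{proof}
A chain as in i) exists: dualize a flag type quotient \cite{OO,LO} ending in the dual of $A$, and append the Frobenius of the superspecial end. Since the $a$-number is one, $M$ has a single generator $m$ over the Dieudonn\'e ring. So $M_i/M_{i+1}$ is spanned by the $i+1$ elements $F^aV^{i-a}m$. By induction any chain as in i) equals $(M_i)$, and these elements are a basis for $i\leqslant g-1$. This proves i), and ii) for $i\leqslant g-2$. The module $M_{g-1}$ is superspecial, so $FM_i=VM_i=M_{i+1}$ for $i\geqslant g-1$. This completes ii).

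The image in iii) is $V^i\omega$, and $V$ is nilpotent on $\omega$ with one-dimensional cokernel. Finally, $F$ and $V$ are adjoint and $M_{g+1}=pM_{g-1}$, which gives iv).
\end{proof}

Consider chains of isogenies $A_0\to A_1\to\dots\to A_g$ in which $A_0$ is a point of $\Sg$ and $\ker(A_i\to A_{i+1})$ has order $p^{i+1}$ and is killed by $F$ and $V$. They are parametrized by a projective $\Sg$-scheme. The locus where $A_0$ has $a$-number one is open and dense in $\Sg$ \cite[4.9]{LO}. Let $\cP^\flat$ be the reduced closure of its preimage. Over that locus $\cP^\flat\to\Sg$ is bijective, by Lemma \ref{LemDieu}.

Write $\omega_i\subset H_i$ for the Hodge and de Rham bundles of $A_i$. Where the $a$-number is one, the images $\Phi_{g-i}$ of $\omega_i\to\omega_0$ define a map to $\Fl$. Let $\cP\subset\cP^\flat\times_{\Ag}\Fl$ be the reduced closure of its graph. It is projective of pure dimension $n$, and possibly singular.

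Since $\cP^\flat$ is reduced, $H_{i+1}\to H_i$ has locally free cokernel $G_i$ of rank $i+1$, and its image contains $\omega_i$. For $0\leqslant i<g$ let $\fr_i$ and $\fs_i$ be the ideals of maximal minors of the maps
\begin{equation}\label{EqMaps}
\im(H_{i+1}\to H_i)/\omega_i\longrightarrow H_0/\omega_0,\qquad \omega_i\longrightarrow\Phi_{g-i}
\end{equation}
on $\cP$. Where the $a$-number is one, the first is injective by Lemma \ref{LemDieu} ii), and the second is surjective. So
$$\fr=\prod_i(\fr_i\fs_i)^2$$
is the unit ideal there.

\subsection{Kodaira--Spencer map}
The next statement concerns the full sheaf of K\"ahler differentials, including its torsion.

\begin{lem}\label{LemKS}
The sheaf $\Omega_\cP$ is locally generated by $g^3+g^2$ elements. The ideal $\fr$ kills both $\Omega_{\cP/\Ag}$ and the image of $\cN$ in $\Omega_\cP$.
\end{lem}
\begin{proof}
Let $\kappa_i:\omega_i\to(H_i/\omega_i)\otimes\Omega_{\cP^\flat}$ be the Kodaira--Spencer maps. Along a tangent vector killed by $\kappa_0,\dots,\kappa_{g-1}$ the varieties $A_0,\dots,A_{g-1}$ are constant. By rigidity so are the isogenies between them, and the last isogeny is Frobenius. Hence the tangent vector is zero. So the matrix coefficients of these $\kappa_i$ generate $\Omega_{\cP^\flat}$, and the first claim follows.

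The image of $H_{i+1}$ is horizontal for the Gauss--Manin connection $\nabla$ and contains $\omega_i$. So $\kappa_i$ takes values in $(\im H_{i+1}/\omega_i)\otimes\Omega_{\cP^\flat}$. Its composite with the first map of \eqref{EqMaps} factors through $\kappa_0$, and therefore vanishes in the differentials relative to $\Ag$. By Cramer's rule $\prod\fr_i$ kills the pullback of $\Omega_{\cP^\flat/\Ag}$.

The sheaf $\Omega_{\cP/\cP^\flat}$ is generated by the coefficients of the second fundamental forms $\Phi_{g-i}\to(\omega_0/\Phi_{g-i})\otimes\Omega_{\cP/\cP^\flat}$. These vanish on the image of $\omega_i$, because it comes from $\cP^\flat$. That image contains $\fs_i\Phi_{g-i}$. So $\prod\fs_i$ kills $\Omega_{\cP/\cP^\flat}$, and $\fr$ kills $\Omega_{\cP/\Ag}$.

Finally, let $u,v\in\omega_0$ come from $\omega_i$ and $\omega_j$, where $(g-i)+(g-j)\leqslant g+1$. The image of $uv$ in $\Omega_\cP$ is $\langle\nabla u,v\rangle$. Here $\nabla u$ comes from $H_{i+1}\otimes\Omega_\cP$ and $v$ comes from $H_{j+1}$. The induced pairing $H_{i+1}\times H_{j+1}\to\mathcal O_\cP$ is zero by Lemma \ref{LemDieu} iv), as $\cP$ is reduced. So $\fs_i\fs_j$ kills the image of $\Phi_{g-i}\cdot\Phi_{g-j}$.
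\end{proof}

\begin{cor}\label{CorBranch}
The map $\cP\to\Sg$ is birational. Outside $\cV(\fr)$, the scheme $\cP$ is smooth and is an open subscheme of the normalization of $\Sg$. Each of its points there defines a smooth branch with conormal space $\cN_\Phi$.
\end{cor}
\begin{proof}
Outside $\cV(\fr)$, the sheaf $\Omega_\cP$ is a quotient of the rank $n$ bundle $\Omega_{\Ag}/\cN$. So $\cP$ is smooth there and unramified over $\Ag$. Being generically bijective, $\cP\to\Sg$ is birational. The rest is Zariski's main theorem.
\end{proof}

At a point of $a$-number one, $\Phi$ is the flag of kernels of the powers of the Cartier operator. For $g=3$ this description of the tangent space is due to Pieper \cite{Pieper}.

\subsection{Degrees}
Prime-to-$p$ quasi-isogenies transport chains and identify their de Rham bundles. So every Hecke correspondence gives, for almost all $p$, an isomorphism
\begin{equation}\label{EqHecke}
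\pi_1^*\cP\cong\pi_2^*\cP\quad\text{over }\Fl_\gamma
\end{equation}
which respects the $H_i$, the $\omega_i$ and $\fr$.

\begin{lem}\label{LemDegree}
There is a line bundle $\cL$ on $\cP$, compatible with \eqref{EqHecke}, such that $\cL$ generates $\fr$, the bundle $\cL\otimes L_\Fl^{-1}$ is globally generated, and $C\lambda-\cL$ is pseudo-effective on every component. Here $C$ does not depend on $p$. In particular $\cL^n=O(D)$.
\end{lem}
\begin{proof}
By Zarhin's trick, $(A_i\times A_i^t)^4$ has a principal polarization. Its $N$-torsion is constant, so it defines a map $\cP\to\mathfrak A_{8g}$. On $\mathfrak A_{8g}$ the determinant of the Hodge bundle is ample over $\ZZ[1/N,\zeta_N]$ \cite{FC}. Hence there is an $e$, independent of $p$, such that
$$\mathcal M=\bigotimes_{i<g}\bigl(\det\omega_i\otimes\det(H_i/\omega_i)^{-1}\bigr)^e$$
and its products with $\omega_i$, $H_i$, $H_i^\vee$ for $i<g$ are globally generated. The ideals $\fr_i$ and $\fs_i$ are ideals of minors of $H_{i+1}\to H_0/\omega_0$ and $\omega_i\to\omega_0$, and $\fr_{g-1}$ is the unit ideal. So a bounded power $\mathcal M^b$ generates $\fr$. Put $\cL=\mathcal M^b\otimes L_\Fl$.

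We now compute numerically on a component of $\cP$, writing $\leqslant$ for the pseudo-effective order. Comparing the Hodge and conjugate filtrations gives $c_1(H_i)=p\,c_1(H_i)$, so $c_1(H_i)=0$. The kernel of $\omega_{i+1}\to\omega_i$ is the whole kernel of $H_{i+1}\to H_i$, so its first Chern class is $c_1(G_i)$. Verschiebung identifies $G_i$ with the Frobenius pullback of the cokernel of $\omega_{i+1}\to\omega_i$. Therefore
$$c_1(\omega_i)-c_1(\omega_{i+1})=-(1-1/p)\,c_1(G_i).$$

The family $A_{g-1}$ is superspecial and has a polarization and a level structure. So it is constant, and $G_{g-1}$ is trivial. Frobenius induces maps $G_i^{(p)}\to G_{i+1}$, which are generically injective by Lemma \ref{LemDieu} ii). Hence $c_1(G_i)\leqslant0$. It follows that $c_1(\omega_i)\leqslant\lambda$ and $\mathcal M\leqslant2eg\lambda$.

The generic surjection $\omega_i\otimes\mathcal M\to\Phi_{g-i}\otimes\mathcal M$ gives $-c_1(\Phi_{g-i})\leqslant g\mathcal M$. Thus $\cL\leqslant C\lambda$. Both classes are nef, so $\cL^n\leqslant C^nD$.
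\end{proof}

\subsection{A uniform Nullstellensatz}
The following lemma is a variant of the classical comparison of differents with the trace, cf.\ \cite{SS}. What matters for us is that the exponent does not depend on $p$.

\begin{lem}\label{LemNull}
Let $(R,\mathfrak m)$ be the local ring of a closed point on a $k$-scheme of finite type. If $\Omega_R$ has $e$ generators and is killed by an ideal $\fa\subset\mathfrak m$, then $\fa^{e+1}=0$.
\end{lem}
\begin{proof}
By Krull's intersection theorem we may assume that $R$ is Artinian. By Nakayama's lemma the kernel $I$ of $R\otimes R\to R$ has generators $\xi_1,\dots,\xi_e$. Given $a_1,\dots,a_e\in\fa$, write $(a_i\otimes1)\xi_i=\sum_jb_{ij}\xi_j$ with $b_{ij}\in I$. Then $\theta=\det(\delta_{ij}\,a_i\otimes1-b_{ij})$ kills $I$ and maps to $a_1\cdots a_e$ in $R$.

Let $(u_j)$ be a $k$-basis of $R$, and suppose that $\sum u_j\otimes v_j$ kills $I$. For $r\in R$ write $ru_j=\sum_lc_{lj}(r)u_l$. Then $rv_l=\sum_jc_{lj}(r)v_j$. Taking $r=u_l$ and summing over $l$ gives
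$$\sum_lu_lv_l=\sum_j\operatorname{Tr}_{R/k}(u_j)\,v_j.$$
So on the annihilator of $I$, multiplication agrees with $\operatorname{Tr}\otimes\mathrm{id}$. Apply this to $(a_0\otimes1)\theta$ with $a_0\in\mathfrak m$. The trace vanishes on $\mathfrak m$, hence $a_0a_1\cdots a_e=0$.
\end{proof}

\section{Unlikely intersections with Hecke invariant cycles}
\subsection{Negligible subvarieties}
Let $T$ be a fixed projective variety with an ample line bundle $L$. In this section a \emph{cycle} on $T$ is a sequence $Z=(Z_p)$ of effective cycles on the reductions of $T$, of pure dimension $m$ and degree $O(D)$. We allow $Z_p$ to be defined over an extension of $k$.

\begin{definition}
A fixed closed subset $W=\cV(J)$ is \emph{negligible} for $Z$ if $L^j\cdot s_j(J;Z)=o(D)$ for all $j\geqslant0$. It is \emph{almost negligible} if this holds for all $j\geqslant1$. It is \emph{admissible} if it is almost negligible and all its nowhere dense closed subsets are negligible.
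\end{definition}

Take $L$ to generate $J$. By Lemma \ref{LemSegre} i), $W$ is negligible exactly when $\Lambda_L(J;Z)=o(D)$. It is almost negligible exactly when it is negligible for a generic hyperplane section of $Z$. So by Lemma \ref{LemSegre} both notions are independent of $L$ and of the choice of $J$, and they pass to closed subsets and finite unions. If $q$ is a finite morphism, then $W$ is (almost) negligible for $q_*Z$ if and only if $q^{-1}(W)$ is so for $Z$.

If $\cV(J)$ is almost negligible we define its \emph{mass}
$$\mu(J;Z)=\lim\frac{s_0(J;Z)}D=\lim\frac{\Lambda_L(J;Z)}D,$$
and we put $\mu(W;Z)=\mu(I_W;Z)$. The mass does not depend on $L$, and it inherits the inequalities of Lemma \ref{LemSegre}.

A cycle $Z$ on $\overline\Fl$ is \emph{invariant} if it is supported in $\Fl$ and
$$L_\Fl^j\cdot s_j(J;\pi_1^*Z)=L_\Fl^j\cdot s_j(J;\pi_2^*Z)$$
for every Hecke correspondence, every fixed ideal $J$ on $\Fl_\gamma$, all $j$ and almost all $p$. Generic hyperplane sections of an invariant cycle are invariant. Since $Z$ misses the boundary, we need not distinguish subsets of $\Fl$ from their closures.

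\begin{thm}\label{ThmNegl}
Let $Z$ be an invariant cycle of dimension $m$. Then every fixed closed subset of $\Fl$ of codimension greater than $m$ is negligible for $Z$.
\end{thm}

The proof takes up the rest of the section. The constants in $\asymp$ and $\lesssim$ depend only on dimensions. In particular they do not depend on degrees or on numbers of components.

\begin{lem}\label{LemAdd}
Let $W=\cV(J)$ be admissible, with irreducible components $W_i=\cV(J_i)$. Suppose that $J$ and $J_i$ have the same integral closure at the generic point of $W_i$. Then $\mu(J;Z)\asymp\sum_i\mu(J_i;Z)$.
\end{lem}
\begin{proof}
For $m=0$ this is a count of points. Let $m\geqslant1$ and $J'=\prod J_i$. There is an ideal $\fa\subset\prod_{i<j}(J_i+J_j)$, with $\cV(\fa)$ nowhere dense in $W$, such that $\fa J$ is integral over $J'$ and $\fa J'$ is integral over $J$. For every valuation we have $\ord J'\leqslant\max_i\ord J_i+\ord\fa$. Hence
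$$\ord J'\leqslant\max(\ord J^2,\ord\fa^2),\qquad\ord J\leqslant\max\bigl(\max_i\ord J_i^2,\ord\fa^4\bigr).$$
As $\mu(\fa;Z)=0$, Lemma \ref{LemSegre} ii) and iii) give the claim with constant $2^m$.
\end{proof}

Let $T'\to T$ be a finite surjective morphism of fixed normal projective varieties. Let $T''$ be a Galois closure, with $T=T''/G$ and $T'=T''/G'$. Suppose that a $G$-invariant cycle $Z''$ on $T''$ pushes forward to $|G'|Z'$ on $T'$ and to $|G|Z$ on $T$.

\begin{lem}\label{LemCover}
Let $W=\cV(J)\subset T$ be irreducible and admissible, and let $W'=\cV(J')$ be a component of its preimage in $T'$. Suppose that $J'$ and $J\mathcal O_{T'}$ have the same integral closure at the generic point of $W'$. Then $\mu(J';Z')\asymp\epsilon\,\mu(J;Z)$ for an integer $\epsilon\geqslant1$. If $T''\to T$ is \'etale over the generic point of $W$, then $\epsilon=\deg(W'/W)$.
\end{lem}
\begin{proof}
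Let $w\in T''$ lie over the generic point of $W'$. Choose an ideal with zero set $\overline{\{w\}}$ which agrees with $J\mathcal O_{T''}$ at $w$. Its $G$-conjugates all have the same mass $\mu_w$. The groups $G$ and $G'$ permute transitively the components over $W$ and $W'$ respectively. So Lemma \ref{LemAdd} gives
$$|G|\,\mu(J;Z)\asymp[G:G_w]\,\mu_w,\qquad|G'|\,\mu(J';Z')\asymp[G':G'_w]\,\mu_w.$$
Take $\epsilon=[G_w:G'_w]$.
\end{proof}

\subsection{An incidence bound}
\begin{lem}\label{LemInterp}
A reduced $W\subset\PP^r_\CC$ of pure codimension $\kappa\geqslant1$ lies in a closed subset of pure codimension $\kappa-1$ and degree $\lesssim(\deg W)^{1-1/\kappa}$.
\end{lem}
\begin{proof}
Let $V\supset W$ be an irreducible component of the zero set of some forms of degree at most $u$, and let $l=\dim V-\dim W\geqslant1$. We show by induction on $l$ that $W$ lies in a set of pure codimension $\kappa-1$ and degree
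$$\lesssim u^{l-1}\deg V+(\deg V)^{1/l}(\deg W)^{1-1/l}.$$
The lemma is the case $V=\PP^r$, $u=1$. For $l=1$ take $V$ itself.

Let $l>1$. In degree $u'\geqslant2ru$ the Hilbert function of $V$ is $\gtrsim u'^{\dim V}\deg V$ (\cite[Corollaire 3]{CP}, as stated in \cite[Theorem 2.6]{Walsh}). That of $W$ is $\lesssim u'^{\dim W}\deg W$ \cite{Chardin}. So some form of degree $u'\asymp u+(\deg W/\deg V)^{1/l}$ vanishes on $W$ and not on $V$. It cuts $V$ into components $V_\alpha$ with $\sum\deg V_\alpha\leqslant u'\deg V$.

Distribute the components of $W$ among the $V_\alpha$ and apply the induction hypothesis. By H\"older's inequality the total degree obtained is
$$\lesssim u'^{\,l-1}\deg V+(u'\deg V)^{1/(l-1)}(\deg W)^{(l-2)/(l-1)}\lesssim u'^{\,l-1}\deg V,$$
because $\deg W\lesssim u'^{\,l}\deg V$. This is the required bound.
\end{proof}

\begin{prop}\label{PropInc}
Let $Z$ be a cycle of dimension $m$ on $\PP^r$ for which all fixed closed subsets of codimension at least $m$ are almost negligible. Let $W$ be admissible of pure codimension $\kappa>m$, with components $W_i$. Then
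$$\sum_i\mu(W_i;Z)\lesssim(\deg W)^{1-1/\kappa}\cdot\lim\frac{\deg Z}D.$$
\end{prop}
\begin{proof}
By Lemma \ref{LemInterp}, and taking cones, $W$ lies in some $V$ of pure codimension $m$ and degree $\lesssim(\deg W)^{1-1/\kappa}$. Treating the components of $V$ separately, it is enough to show for irreducible $V\supset W$ that
$$\sum_i\mu(W_i;Z)\lesssim\deg V\cdot\lim(\deg Z/D).$$

The set $V$ is negligible for a generic hyperplane section of $Z$. By Lemma \ref{LemProduct} with $\fb=I_V$, the diagonal is almost negligible for $V\times Z$. B\'ezout's theorem reads
$$\deg V\deg Z=\int(1+h)^{r+1}\cap s(\Delta;V\times Z),$$
so $\mu(\Delta;V\times Z)=\deg V\cdot\lim(\deg Z/D)$. By Lemma \ref{LemProduct} again, the diagonal copy of $W$ is admissible for $V\times Z$. Regard $I_W$ and $I_{W_i}$ as ideals on the second factor. Monotonicity and Lemma \ref{LemAdd} give
$$\mu(\Delta;V\times Z)\geqslant\mu(\Delta+I_W;V\times Z)\asymp\sum_i\mu(\Delta+I_{W_i};V\times Z).$$

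It remains to bound the $i$-th summand from below. Let $v=\dim V$. Choose $y$ so that its centre misses $V$ and also the projective tangent cone of $V$ at the generic point $w$ of $W_i$. Put $J=\Delta_y+I_{W_i}$. By \eqref{EqGraph}, $\cV(J)$ is admissible for $\PP^v\times Z$, and $\mu(J;\PP^v\times Z)=\mu(W_i;Z)$.

Consider the local ring of $V\times\PP^r$ at the generic point of the diagonal copy of $W_i$. Its maximal ideal is $\Delta+I_{W_i}$. Its tangent cone is the product of the tangent cone of $V_{\CC(w)}$ at $w$ and the normal space of $W_i$. By the choice of $y$, the linear parts of the elements of $J$ vanish together only at the vertex. So $J$ and $\Delta+I_{W_i}$ have the same integral closure in this ring.

Let $\widetilde V$ be the normalization of $V$. Apply Lemma \ref{LemCover} to $\widetilde V\times\PP^r\to\PP^v\times\PP^r$ and the product cycles. Take $W'$ dominating the diagonal copy of $W_i$, and $J'=\Delta+I_{W_i}+I_{W'}^a$ with $a$ large. We obtain
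\[
\mu(\Delta+I_{W_i};V\times Z)\geqslant\mu(J';\widetilde V\times Z)\gtrsim\mu(J;\PP^v\times Z)=\mu(W_i;Z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmNegl}]
We use induction on $m$. All fixed closed subsets of codimension at least $m$ are almost negligible. This is trivial for $m=0$, and otherwise it is the induction hypothesis for a hyperplane section.

Suppose that $W$ is an irreducible counterexample of largest codimension $\kappa>m$. Then every fixed closed set of pure codimension $\kappa$ is admissible, and $\mu(W;Z)>0$. Let $W_\gamma=\pi_2(W')$ be a translate. Apply Lemma \ref{LemCover} to normal compactifications of $\pi_1$ and $\pi_2$. By invariance,
$$\deg(W'/W)\,\mu(W;Z)\asymp\mu(W';\pi_1^*Z)=\mu(W';\pi_2^*Z)\asymp\deg(W'/W_\gamma)\,\mu(W_\gamma;Z).$$
With \eqref{EqDelta} this gives $\mu(W_\gamma;Z)\geqslant\eta\,\delta(W_\gamma)\geqslant\eta\deg W_\gamma$, where $\eta>0$ does not depend on the translate.

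Take distinct translates $W_1,\dots,W_t$. Choose a finite linear projection $q:\overline\Fl\to\PP^r$, with $r=\dim\Fl$, under which their images are distinct. The hypotheses of Proposition \ref{PropInc} hold for $q_*Z$ and $\bigcup q(W_i)$. By monotonicity $\mu(W_i;Z)\leqslant\mu(q(W_i);q_*Z)$. Hence
$$\eta\sum_i\deg W_i\lesssim\Bigl(\sum_i\deg W_i\Bigr)^{1-1/\kappa}\lim\frac{\deg Z}D.$$
This is false for large $t$.
\end{proof}

\section{Transversality theorems}
\subsection{The intersection number}
The Hodge--Tate period map was used to prove the vanishing of Chern classes by Esnault and Harris \cite{EH}. We apply that idea to the tube around $\Sg$.

\begin{prop}\label{PropClass}
Let $X\subset\Ag$ be a closed subvariety over $\overline\QQ$ of dimension $c$. Then $X_p\cdot\Sg=\vol(X)f_g(p)$ for all large $p$.
\end{prop}
\begin{proof}
Choose a prime $\ell$ not dividing $|\Sp_{2g}(\mathbb F_p)|$. We first show that
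\begin{equation}\label{EqVanish}
\widetilde Q_\sigma(\omega)\cdot[\Sg]=0\quad\text{for every strict partition }\sigma\neq\sigma^0\text{ of }n.
\end{equation}
As $\sigma$ is not contained in $\sigma^0$, there is an $i$ with $2i-1\leqslant g$ and $\sigma_i\geqslant g+2-2i$. So on the Schubert variety \eqref{EqSchubert} we have $\dim(R\cap U_{2i-1})\geqslant i$. Take the flag $U_\bullet$ to be defined over $\QQ_p$.

Let $\mathcal T$ be the tube of $\Sg$ in the analytic space of $\Ag$ over $\CC_p$. Let $\mathcal T_\infty\to\mathcal T$ be the $\Sp_{2g}(\ZZ_p)$-torsor which trivializes the Tate module. The Hodge--Tate period map $\mathcal T_\infty\to LG$ pulls $R^\vee$ back to $\omega$ \cite[Theorem III.1.2]{Scholze}. It sends a point $A$ over a complete algebraically closed field $C$ to $\Lie A\subset C^{2g}$.

On the Fargues--Fontaine curve, the modification of $\mathcal O^{2g}$ along $\Lie A$ is the bundle attached to the reduction of $A[p^\infty]$ \cite[Proposition 5.1.6]{SW}. In our case it is semistable of slope $1/2$. The space $U_{2i-1}$ defines a subbundle of rank $2i-1$ and degree $\dim(\Lie A\cap U_{2i-1,C})$. This degree is therefore less than $i$. So the period map misses the Schubert variety, and $\widetilde Q_\sigma(\omega)$ vanishes in $H^{2n}(\mathcal T_\infty,\ZZ/\ell^e)$ for all $e$.

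Pullback from $\mathcal T$ is injective, since the covering group has order prime to $\ell$. As $\Ag$ is smooth, $H^*(\Sg,\ZZ/\ell^e)\cong H^*(\mathcal T,\ZZ/\ell^e)$ \cite[Corollary 3.5]{Berk}. This proves \eqref{EqVanish}.

The toroidal compactifications of \cite{FC} identify the $\ell$-adic cohomology of $\Ag$ over $k$ and over $\CC$, with and without compact supports. Embed $\QQ_\ell$ in $\CC$ and represent $[\Sg]$ by a closed form $\alpha$ with compact support. Its class is fixed by every normalized prime-to-$p$ Hecke operator $T_\gamma$. Hence $X_p\cdot\Sg=\int_XT_\gamma\alpha$.

The forms $T_\gamma\alpha$ are uniformly bounded in the invariant metric. As the degree of $\gamma$ tends to infinity, Hecke points equidistribute in $\Gamma\backslash\Sp_{2g}(\mathbb R)$ \cite{COU}. So the $T_\gamma\alpha$ converge pointwise to an invariant form $\bar\alpha$. Since $X$ has finite volume, dominated convergence gives $X_p\cdot\Sg=\int_X\bar\alpha$.

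The forms $\alpha$ and $\bar\alpha$ have the same integrals against invariant forms. By \eqref{EqVanish} and Section \ref{SecForms}, $\bar\alpha$ is a multiple of $\Theta$. Pairing with $\lambda_1^n$ shows that the multiple is $f_g(p)$.
\end{proof}

\begin{rem}
For $g\leqslant4$, van der Geer and Harashita \cite{GH} compute $[\Sg]$ as a multiple of $\Theta$. For general $g$, Theorem 1.1 of the arXiv version of \cite{GH} has the monomial $\lambda_g\lambda_{g-2}\cdots$ where we find $\Theta$. The two differ for $g=5$. We do not use that statement.
\end{rem}

\subsection{Complementary dimension}
\begin{proof}[Proof of Theorem \ref{ThmA}]
We saw in Section \ref{SecForms} that $\vol(X)>0$. Let $Y\subsetneq X$ be the fixed closed set defined by the $Y_p$. On $\Fl$ consider the fixed ideal
$$J=I_Y\cdot\operatorname{Ann}\bigl(\operatorname{coker}(\cN\to\Omega_X\otimes\mathcal O_\Fl)\bigr).$$
The preimage of $X$ in $\Fl$ is irreducible of codimension $n$. By non-degeneracy $\cV(J)$ is a proper subset of it, and so has codimension greater than $n$.

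Embed $\Ag$ in $\PP^r$ by a power $h$ of $\lambda$. Replace $\cL$ by $\cL^a\otimes\lambda^b$ with $a,b$ fixed. We may then assume that $\cL$ also generates $J$ and $I_X$, and that $\cL-h$ and $T\Ag\otimes\cL$ are globally generated on $\cP$.

\emph{Step 1: The bad part of the intersection.} Let $I=X\times_{\Ag}\cP$. By Lemma \ref{LemKS}, $\fr$ multiplies $\Omega_I$ into the image of $\Omega_X$. The ideal $J$ multiplies this into the image of $\cN$, which is killed by $\fr$. So $J\fr^2$ kills $\Omega_I$.

Put $e=g^3+g^2+1$. By Lemma \ref{LemNull}, $(J\fr^2)^e$ vanishes in the local ring of $I$ at every closed point of $I\cap\cV(J\fr)$. Therefore
$$\fb=I_X+(J\fr^2)^e$$
defines an open and closed subscheme $B\subset I$. At a point of $I\setminus B$ the map $\cN\to\Omega_X$ is surjective. By Corollary \ref{CorBranch}, the points of $I\setminus B$ give distinct transversal pairs $(x,\cW)$ with $x\notin Y$.

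\emph{Step 2: We have $\Lambda_\cL(J;\cP)=o(D)$.} Cut $\cP$ by $j$ generic sections of $\cL$ and push forward to $\Fl$. The resulting cycle $Z_j$ has dimension $n-j$. It has degree $O(D)$ by Lemma \ref{LemDegree}, and it is invariant by \eqref{EqHecke}. Theorem \ref{ThmNegl} gives $\cL^j\cdot s_j(J;\cP)=s_0(J;Z_j)=o(D)$ for each $j$.

\emph{Step 3: We have $\Lambda_\cL(I_X+\fr;\cP)=o(D)$.} Let $\cP'$ be the blow-up of $\fr$, with exceptional divisor $R$. Then $\cL'=\cL-R$ is globally generated. Let $Z\subset\cP'$ be a variety of dimension $m\geqslant1$ not contained in $R$, and let $H'$ be a generic divisor of $\cL'$. We claim that
\begin{equation}\label{EqSlice}
\Lambda_\cL(I_X+\fr;Z)\leqslant\Lambda_\cL(I_X+\fr;Z\cap H')+\Lambda_\cL(I_X;Z\cap R).
\end{equation}

Let $E$ be the exceptional divisor of the blow-up of $I_X+\fr$ on $Z$. The class $\mathcal A=\cL-E=\cL'+(R-E)$ is nef. The divisor $R-E$ is effective. It contains, with the same multiplicities, the strict transforms of those components of $Z\cap R$ on which $I_X$ does not vanish. So
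\begin{align*}
\mathcal A^{m-1}\cdot(R-E)&\geqslant\cL^{m-1}\cdot R-\Lambda_\cL(I_X;Z\cap R),\\
\mathcal A^{m-1}\cdot\cL'&=\cL^{m-1}\cdot\cL'-\Lambda_\cL(I_X+\fr;Z\cap H').
\end{align*}
Adding these gives \eqref{EqSlice}.

Let $R_i$ be $R$ cut by $i$ generic sections of $\cL'$. The intersection of $n$ such sections misses $R$. So iterating \eqref{EqSlice} gives
$$\Lambda_\cL(I_X+\fr;\cP)\leqslant\sum_{i<n}\Lambda_\cL(I_X;R_i).$$
Each $R_i$ has dimension less than $n$ and $\cL$-degree at most $\cL^n$. Since $\cV(I_X)\subset\Fl$ has codimension $n$, the argument of Step 2 applies to each summand.

\emph{Step 4: Conclusion.} The ideal $\fb$ contains $J^e(I_X+\fr)^{2e}$. By Steps 2 and 3 and Lemma \ref{LemSegre} ii), $\Lambda_{3e\cL}(\fb;\cP)=o(D)$. Let $\widetilde\cP$ be the normalization of $\cP$ and $\overline X$ the closure of $X$ in $\PP^r$. By the definition of the intersection product \cite[Proposition 6.1]{Fulton},
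$$X_p\cdot\Sg=\#(I\setminus B)+\int c(T\Ag)\cap s(\Delta+\fb;\overline X\times\widetilde\cP).$$
The integral is a sum over the connected components of the preimage of $B$ in $\widetilde\cP$. By Lemmas \ref{LemProduct} and \ref{LemSegre} i), the absolute values of its summands add up to $o(D)$.

Branches of $\Sg$ correspond to points of its normalization, and the fibres of $\widetilde\cP$ over these points are connected. An isolated pair which does not come from $I\setminus B$ therefore corresponds to one of the summands. By the birational invariance of Segre classes, that summand is the intersection multiplicity of the pair, which is at least $1$. This proves ii) and iii). It also shows that the number of transversal pairs is $X_p\cdot\Sg+o(D)$. Now i) follows from Proposition \ref{PropClass}.
\end{proof}

\subsection{Hodge generic families}
\begin{proof}[Proof of Theorem \ref{ThmB}]
Choose a smooth Hodge generic point $x\in X(\CC)$, and lift a neighbourhood of it to the Siegel space. Consider the holomorphic map to $\CC^c$ given by the periods $\tau_{ij}$ with $i\leqslant j$ and $i+j\leqslant g+1$. Their differentials span a space $\cN_\Phi$.

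If $X$ is degenerate, this map is nowhere submersive. So its fibre has a component through $x$ of dimension greater than $\dim X-c$. This is an atypical intersection of the lift of $X$ with an algebraic subvariety of codimension $c$. By the Ax--Schanuel theorem \cite[Theorem 1.1]{MPT}, its image lies in a proper weakly special subvariety. But $\Sp_{2g}$ is almost simple, so the only positive-dimensional weakly special subvariety through a Hodge generic point is $\Ag$. Hence $X$ is non-degenerate.

Let $X^{\rm cl}$ be the closure of $X$ in $\Ag$. Let $Y\subsetneq X^{\rm cl}$ be any fixed closed set containing $X^{\rm cl}\setminus X$. Injectivity of $\cN_\Phi\to\Omega_X$ is an open condition, so it holds for some flag at a smooth $\overline\QQ$-point outside $Y$. General hyperplane sections through that point give a non-degenerate subvariety $X'\not\subset Y$ of dimension $c$ over $\overline\QQ$. By Theorem \ref{ThmA} i) and iii), $X'_p\setminus Y_p$ has a supersingular point for almost all $p$. This gives both remaining assertions.
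\end{proof}

\section{Examples}
\subsection{Hyperelliptic curves of genus $5$}
\begin{proof}[Proof of Theorem \ref{ThmC}]
Here $c=9=\dim\mathfrak H_5$. Ordering the branch points gives a map of degree $12!$ from $M_{0,12}$ to the coarse hyperelliptic locus. Apply Theorem \ref{ThmA} to the closure $X$ of a component of $\mathfrak H_5$ in $\mathfrak A_5$. Let $Y$ consist of the boundary and the curves with extra automorphisms. It suffices to show that
$$\int_{M_{0,12}}\lambda_5(\lambda_3\lambda_1-2\lambda_4)=\frac{77}2,$$
since positivity of this number also gives non-degeneracy. The integral equals the corresponding Chern number on $\overline M_{0,12}$ \cite[Corollary 5.23]{CKS}.

Faber and Pandharipande \cite{FP} evaluated $\lambda_g\lambda_{g-1}$ on the hyperelliptic locus. In terms of Bernoulli numbers their result reads
$$b_g:=\int_{\overline M_{0,2g+2}}\lambda_g\lambda_{g-1}=\frac{(2^{2g}-1)|B_{2g}|}g.$$
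Thus $b_1,\dots,b_5$ are $\frac12,\frac14,\frac12,\frac{17}8,\frac{31}2$.

The formula of Cornalba and Harris \cite{CH} expresses $\lambda_1$ through boundary divisors. The class $\lambda_5$ vanishes on those which split the branch points into even subsets. For $j=1,2$, each of the $\binom{12}{2j+1}$ divisors $\overline M_{0,2j+2}\times\overline M_{0,12-2j}$ has coefficient $j(5-j)/22$. On such a divisor the Hodge bundle is a direct sum, and the top Chern classes of the summands have square zero. So $\lambda_5\lambda_3$ has degree $b_jb_{5-j}$ on it. The integral is therefore
\[
220\cdot\frac4{22}\cdot\frac{17}{16}+792\cdot\frac6{22}\cdot\frac18-2\cdot\frac{31}2=\frac{77}2.\qedhere
\]
\end{proof}

\subsection{Other families}
The following families have generically finite period maps. They are Hodge generic: the hypersurfaces by \cite{Beauville}, and the others because their closures contain the hyperelliptic Jacobians, whose monodromy has finite index \cite{ACampo}.

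\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c|c}
Family & $g$ & dimension & $c$\\
\hline\hline
Smooth plane quintics & $6$ & $12$ & $12$\\
Curves of genus $8$ with a vanishing theta null & $8$ & $20$ & $20$\\
Pryms of \'etale double covers of genus $11$ curves & $10$ & $30$ & $30$\\
Intermediate Jacobians of cubic threefolds & $5$ & $10$ & $9$
\end{tabular}
\end{center}

By Theorem \ref{ThmB}, every dense open subset of each family has supersingular members in all large characteristics. In the first three rows Theorem \ref{ThmA} counts them. Theorem \ref{ThmB} also shows that the supersingular points, taken over all $p$, are Zariski dense in the moduli stack over $\ZZ$ of curves of genus $g\leqslant8$, and in that of hyperelliptic curves of genus $g\leqslant5$. These are exactly the genera allowed by the dimension count.

\end{document}
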